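\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\phi}{\varphi}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ASL}{\mathrm{ASL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Mat}{\mathrm{Mat}}
\DeclareMathOperator{\tr}{tr}

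\begin{document}

\title{Uniform super approximation for affine actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geq 2$. Let $R$ be a finite commutative ring, such as $\Z/q\Z$, let $S$ be any generating set of $\SL_n(R)$, and let $v\in R^n$ be primitive. We prove that the graph on $R^n$ joining $x$ to $x+v$ and to $sx$, $s\in S$, has a spectral gap bounded below in terms of $n$ and $|S|$ alone. No modulus and no generating set is excluded. The method also gives a criterion for relative property (T) for thin groups over finitely generated rings, and a spectral gap for Euclidean isometries with transcendental entries.
\end{abstract}
\maketitle

\section{Introduction}

Let $S$ be a finite symmetric subset of a group and let $\pi$ be a unitary representation of that group. Put
$$\Delta=\Big(\frac1{|S|}\sum_{s\in S}\pi(s)\Big)-1 .$$
We say that $S$ has \emph{spectral gap} $\varepsilon$ on $\pi$ if $\langle \Delta f,f\rangle\leq-\varepsilon\|f\|^2$ for all $f$. Cayley or Schreier graphs of bounded degree form a \emph{family of expanders} if one $\varepsilon>0$ works for the functions of mean zero on all of them. A finitely generated group of integer matrices has \emph{super approximation} if the Cayley graphs of its reductions modulo all $q$ form such a family.

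The first explicit expanders were found by Margulis \cite{Mar73}. They come from the action of $\ASL_2(\Z)=\SL_2(\Z)\ltimes\Z^2$ on $(\Z/q\Z)^2$. Thin groups were reached by Bourgain and Gamburd \cite{BG08} for prime moduli. Their method was carried to perfect Zariski closure and square free moduli in \cite{GV12}, and to simple Zariski closure and all moduli in \cite{BV12,HdS21}. For affine groups there is the following result.

\begin{thmx}[Tang--Zhang \cite{TZ23}]
Every finitely generated Zariski dense subgroup of $\ASL_2(\Z)$ has super approximation.
\end{thmx}

In these theorems the generators are fixed in characteristic zero, and the gap depends on them. The proofs begin with the fact that distinct matrices of word length at most $c\log q$ stay distinct modulo $q$, where $c$ depends on the size of the entries. This is lost for an arbitrary generating set modulo $q$. It is also lost for the finite quotients of a group with transcendental entries. Lubotzky and Weiss \cite{LW93} asked how expansion depends on the generators, and the expected answer in bounded rank includes the following.

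\begin{conj}[see \cite{Bre14}]\label{conj}
Fix $n\geq2$ and $r$. The Cayley graphs of $\SL_n(F)$, for all finite fields $F$ and all symmetric generating sets of size at most $r$, form a family of expanders.
\end{conj}

The strongest result we know in this direction extends a theorem of Breuillard and Gamburd \cite{BrG10} for $\SL_2$. We quote a special case.

\begin{thmx}[Becker--Breuillard \cite{BB26}]\label{BB}
Fix $n\geq 2$, $r$ and $0<\delta<1$. There is a set of primes, with at most $x^\delta$ members up to $x$, such that the Cayley graphs of $\mathrm{PSL}_n(\mathbb F_p)$, for all $p$ outside this set and all symmetric generating sets of size at most $r$, form a family of expanders.
\end{thmx}

Lindenstrauss and Varj\'u \cite{LV16a} bound the gap in $\ASL_n(\mathbb F_p)$ by the gap of the linear part, so affine groups expand uniformly for almost all primes as well; see also \cite{BB26}. The proof of Theorem \ref{BB} transfers Breuillard's height gap theorem \cite{Bre11} from characteristic zero, and its authors explain that this cannot remove the exceptional primes. The uniformity of Margulis's family was raised by Pham \cite{Pha19}.

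Our main theorem proves uniform expansion of the affine action, with no exceptional moduli, for all generating sets that contain a primitive translation. It uses no spectral gap for the linear part. A vector is \emph{primitive} if its entries generate the unit ideal.

\begin{theorem}\label{main}
For $n\geq 2$ and $r\geq1$ there is $\varepsilon=\varepsilon(n,r)>0$ with the following property. Let $R$ be a finite commutative ring. Let $S$ be a symmetric generating set of $\ASL_n(R)$, with $|S|\leq r$, which contains the translation by a primitive vector. Then $S$ has spectral gap $\varepsilon$ on every unitary representation of $\ASL_n(R)$ with no nonzero vector fixed by $R^n$.

In particular, the Schreier graphs on $R^n$, for all such $R$ and $S$, form a family of expanders.
\end{theorem}

Thus every eigenvalue above $-\varepsilon$ in the Cayley graph of $\ASL_n(R)$ comes from $\SL_n(R)$. As far as we know, Theorem \ref{main} is new already for $n=2$ and each of the families $R=\mathbb F_p$, $R=\Z/2^k\Z$ and $R=\mathbb F_{2^k}$. One consequence concerns Cayley graphs one rank higher.

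\begin{corollary}\label{cayley}
Fix $n\geq2$ and $r$. Let $R$ run over all finite commutative rings, $S$ over all symmetric generating sets of $\SL_n(R)$ of size at most $r$, and $v,v'$ over all primitive vectors in $R^n$. The Cayley graphs of $\SL_{n+1}(R)$ with respect to
$$\begin{pmatrix}s&0\\0&1\end{pmatrix}\ (s\in S),\qquad\begin{pmatrix}1&\pm v\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\ \pm v'^{\,t}&1\end{pmatrix}$$
form a family of expanders.
\end{corollary}

The linear part need not be all of $\SL_n$. For a field $F$, call a subgroup of $\GL_n(F)$ \emph{$n$-irreducible} if all its subgroups of index at most $n$ are absolutely irreducible. Absolutely irreducible groups with connected Zariski closure are examples. So are absolutely irreducible finite quasisimple groups whose order is large in terms of $n$.

\begin{theorem}\label{main1}
For $n\geq2$ and $r\geq 1$ there are $C,\varepsilon>0$ with the following property. Let $R$ be a finite commutative ring. Suppose $h_1,\dots,h_r\in\SL_n(R)$ generate a group $H$ whose image over every residue field of $R$ is $n$-irreducible and of order greater than $C$. Let $v\in R^n$, and let $V$ be the additive group generated by $Hv$.

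Suppose $V$ is a normal subgroup of a group $E$, and $S=\{s_1,\dots,s_r\}\subset E$ is a symmetric set containing $v$ such that conjugation by $s_i$ acts on $V$ as $h_i$. Then $S$ has spectral gap $\varepsilon$ on every unitary representation of $E$ with no nonzero $V$-fixed vector.
\end{theorem}

For example, let $\Gamma\subset\SL_n(\cO)$ be finitely generated, infinite and $n$-irreducible, where $\cO$ is a finitely generated domain of any dimension and characteristic. After one nonzero element of $\cO$ is inverted, the hypothesis on $H$ holds for the image of $\Gamma$ over every finite quotient of $\cO$.

The method also applies to infinite groups. Relative property (T) for a pair $(\Gamma\ltimes\cO^n,\cO^n)$ was proved by Burger \cite{Bur91} for large subgroups of $\SL_n(\Z)$, and by Shalom \cite{Sha99} and Kassabov \cite{Kas07} for groups generated by elementary matrices over finitely generated rings. In the next theorem the ring has any dimension and the group may be thin.

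\begin{theorem}\label{relT}
Let $n\geq2$, let $\cO$ be a finitely generated commutative ring, and let $\Gamma\subset\SL_n(\cO)$ be a finitely generated group whose additive span is $\Mat_n(\cO)$. Suppose $\chi(\Gamma)$ is $n$-irreducible for every homomorphism $\chi$ from $\cO$ to a field with $\chi(\cO)$ infinite. Then $(\Gamma\ltimes\cO^n,\cO^n)$ has relative property (T) if and only if no homomorphism $\cO\to\C$ maps $\Gamma$ to a bounded group.
\end{theorem}

Finally we turn to the Euclidean analogue. For $t>0$, let the isometry $x\mapsto gx+b$ of $\R^n$ act on $L^2(\mathbb S^{n-1})$ by
$$\pi_t(g,b)f(\xi)=e^{2\pi it\langle\xi,b\rangle}f(g^{-1}\xi).$$
Lindenstrauss and Varj\'u \cite{LV16b} proved a gap uniform in $t\geq1$, and deduced smoothness of self-similar measures, assuming that the rotation parts have a spectral gap in $\SO(n)$. That assumption is known for algebraic entries \cite{BdS16}. When a translation is present we can dispense with it.

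\begin{theorem}\label{euclid}
Let $n\geq3$. Let $S\subset\SO(n)\ltimes\R^n$ be a finite symmetric set which contains a nonzero translation and whose rotation parts generate a dense subgroup of $\SO(n)$. Then there is $\varepsilon>0$ such that $S$ has spectral gap $\varepsilon$ on $\pi_t$ for all $t\geq1$.
\end{theorem}

\begin{corollary}\label{selfsim}
Let $n\geq3$ and $0\neq v\in\R^n$. Let $S\ni1$ be a finite symmetric set generating a dense subgroup of $\SO(n)$. Choose $g_1,g_2,\ldots\in S$ and the signs below uniformly and independently. For every $j$ there is $\lambda_0<1$ such that the law of $\sum_{k\geq0}\pm\lambda^kg_1\cdots g_kv$ has a $C^j$ density for all $\lambda\in(\lambda_0,1)$.
\end{corollary}

We do not prove Conjecture \ref{conj}. The translation in $S$ is essential to our argument, and we do not know whether Theorems \ref{main} and \ref{euclid} hold without it. Our constants come from compactness and are not explicit.

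\section{Notations and methodology}\label{method}

Throughout, $n\geq2$ and $d=n^2$. We fix a finitely generated commutative ring $\cO$ and a group $\Gamma\subset\SL_n(\cO)$ with a finite symmetric generating set $\Sigma$. The word length of $g\in\Gamma$ is $|g|$. Let $\cA\subset\Mat_n(\cO)$ be the additive span of $\Gamma$, which is a ring. Let $\cZ\subset\cO$ be the ring of scalar matrices in $\cA$. A ring homomorphism $\rho:\cA\to\Mat_n(\C)$ is \emph{unitary} if $\rho(\Gamma)\subset\mathrm U(n)$. The $l$-fold convolution of a measure $\mu$ is $\mu^{(l)}$.

Let $X=\mathrm{Hom}(\cA,\R/\Z)$. It is a compact group, and a right $\cA$-module under $(\phi a)(x)=\phi(ax)$. With $\|\cdot\|$ the distance to $0$ in $\R/\Z$, put
$$N(\phi)=\max_{g\in\Gamma}2^{-|g|}\|\phi(g)\| .$$
This function is continuous and subadditive, and it vanishes only at $0$. For $a\in\cA$ define
$$\kappa(a,\phi)=\frac{N(\phi a)}{N(\phi)}\quad(\phi\neq0),\qquad\kappa(a,0)=0,$$
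and write $\kappa(a)$ for this function of $\phi$. For $a,b\in\cA$ and $g\in\Gamma$,
\begin{equation}\label{kappa}
\kappa(a\pm b)\leq\kappa(a)+\kappa(b),\qquad\kappa(ab,\phi)=\kappa(a,\phi)\,\kappa(b,\phi a),\qquad\kappa(g)\leq2^{|g|}.
\end{equation}
In particular each $\kappa(a)$ is bounded.

A sequence $(\nu_i)$ of Borel probability measures on $X\setminus\{0\}$ is \emph{admissible} if $N\to0$ in $\nu_i$-probability and $\|\nu_is-\nu_i\|\to0$ in total variation for all $s\in\Sigma$. Let $\cM$ be the set of $\Gamma$-invariant means $m$ on the bounded Borel functions on $X$ such that $m(0<N<\eta)=1$ for every $\eta>0$. The limit of an admissible sequence along a nonprincipal ultrafilter belongs to $\cM$.

A failure of spectral gap produces an admissible sequence. This step is standard; see \cite{Bur91,Sha99,CT11}.

\begin{lemma}\label{spectral}
For each $i$, let $V_i$ be an abelian normal subgroup of a group $E_i$. Suppose $V_i=\cA v_i$ is a left $\cA$-module, and each $s\in\Sigma$ acts on it as conjugation by some $s^{(i)}\in E_i$. Let $\pi_i$ be a unitary representation of $E_i$ with no nonzero $V_i$-fixed vector. Suppose a unit vector $f_i$ is moved by at most $\varepsilon_i\to0$ by $v_i$ and by all $s^{(i)}$. Embed the dual group $\widehat V_i$ in $X$ by $\xi\mapsto(a\mapsto\xi(av_i))$. Then the spectral measures $\nu_i$ of $f_i$ with respect to $V_i$ form an admissible sequence.
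\end{lemma}

\begin{proof}
There is no fixed vector, so $\nu_i(\{0\})=0$. The translates of $\nu_i$ by $\Sigma$ are the spectral measures of the vectors $\pi_i(s^{(i)})f_i$, so they are within $2\varepsilon_i$ of $\nu_i$. For each $g\in\Gamma$,
$$\int|e^{2\pi i\phi(g)}-1|^2\,d\nu_i(\phi)=\|\pi_i(gv_i)f_i-f_i\|^2\leq(2|g|+1)^2\varepsilon_i^2 .$$
Hence $N\to0$ in probability.
\end{proof}

Call $P\in\cZ$ \emph{contracting} if, for every admissible sequence $(\nu_i)$ and all $\Gamma$-invariant Borel functions $J_i:X\to\Z_{\geq0}$,
\begin{equation}\label{contract}
e^{J_i(\phi)/4}N\big(\phi P^{J_i(\phi)}\big)\longrightarrow0\qquad\text{in $\nu_i$-probability.}
\end{equation}
No bound is placed on $J_i$. This is why the size of the modulus will play no role. The following proposition is the core of the paper.

\begin{proposition}\label{key}
Let $\chi$ be a homomorphism from $\cO$ to a field such that $\chi(\Gamma)$ is infinite and $n$-irreducible. Then there is a contracting $P\in\cZ$ with $\chi(P)\neq0$. It may be chosen with $\|\rho(P)\|<1$ for all unitary $\rho$.
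\end{proposition}

On a finite module, \eqref{contract} forces a power of $P$ to kill $\phi$. So Theorem \ref{main} will follow by applying Proposition \ref{key} to generic matrices, and checking that the contracting scalars generate an ideal of bounded index in $R$. This is done in Section \ref{finite}.

\subsection{Sketch of proof for Proposition \ref{key}}
Suppose first that $\cO=\Z$ and $\Gamma$ is Zariski dense. Then $X$ is a torus, which near $0$ looks like a real vector space, and $\log N(\phi w)$ drifts upward along a random word $w$. An almost invariant measure allows no drift, so there are no admissible sequences. For larger $\cO$ this argument breaks down in two ways. The group $X$ is no longer locally a vector space of finite dimension. Moreover admissible sequences may exist, since a unitary $\rho$ gives invariant measures close to $0$. We proceed as follows.

\begin{enumerate}
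\item[(a)] The growth rate of $\kappa(t^k)$ under the means in $\cM$ defines a ring seminorm $\sigma$ on $\cZ$. By a theorem of Berkovich, $\sigma$ is a maximum of absolute values. These replace the real place used above.
\item[(b)] Reversibility gives Gaussian tails for $\log\kappa(w)$. Also, a typical word of length $l$ is a signed sum of $l^{O(1)}$ random words, because $\cA$ has polynomial growth. Together these facts show that the coordinates of a typical word have $\sigma\leq e^{o(l)}$.
\item[(c)] By ping-pong, $\Gamma$ is therefore bounded at each nondegenerate absolute value in (a). An almost law gives a scalar $P$ which is small at all the Archimedean ones. The definition of $N$ then forces $\sigma(P)<1/2$.
\item[(d)] This controls $P^k$ only for fixed $k$ as $i\to\infty$. To reach arbitrary powers, we move each $\phi$ along its $P$-orbit to a place where the contraction would begin to fail. Doing this smoothly gives another admissible sequence, to which (c) applies.
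\end{enumerate}

\begin{remark}
The use of almost laws at the Archimedean places is taken from the proof of the height gap theorem by Chen, Hurtado and Lee \cite{CHL21}. We do not use that theorem, nor any product or sum-product theorem.
\end{remark}

\section{Preliminaries on linear groups}\label{linear}

\begin{lemma}\label{semisimple}
Let $K$ be algebraically closed, and let $H\subset\GL_n(K)$ be $n$-irreducible with $\det H$ finite. Then the identity component $\mathbb G$ of its Zariski closure is semisimple, possibly trivial.
\end{lemma}

\begin{proof}
The radical of $\mathbb G$ has at least one and at most $n$ nonzero weight spaces, and $H$ permutes them. The stabilizer of one has index at most $n$, so that weight space is $K^n$. The radical is thus a connected group of scalars with finitely many determinants, and it is trivial.
\end{proof}

The next lemma is Tits's ping-pong argument \cite{Tit72}. We give the proof because our fields need not be locally compact.

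\begin{lemma}\label{pingpong}
Let $K$ and $H$ be as in Lemma \ref{semisimple}, and let $|\cdot|$ be an absolute value on $K$. Suppose some $g\in H$ has an eigenvalue of absolute value greater than $1$. Then there are $y_1,y_2\in H$ and $c>0$ such that every reduced word of length $l$ in $y_1^{\pm1},y_2^{\pm1}$ has norm at least $ce^{cl}$.
\end{lemma}

\begin{proof}
Replace $g$ by a power lying in $H^\circ=H\cap\mathbb G$. On a suitable exterior power of $K^n$, it has a simple eigenvalue $\alpha$ with $|\alpha|>1$, and all other eigenvalues are smaller in absolute value. Let $W$ be the composition factor under $\mathbb G$ in which $\alpha$ occurs. It suffices to prove the bound for the norms on $W$, and we work on $W$ from now on.

The sequence $\alpha^{-k}g^k$ converges to an operator $\Pi$ of rank one. Let $\beta_k$ be a matrix entry of $g^{-k}$ of largest absolute value. Since $\mathbb G$ is semisimple, $g$ has determinant $1$ on $W$, so $|\beta_k|$ is bounded below. Hence $\gamma_k=\alpha^k\beta_k$ satisfies $|\gamma_k|\to\infty$.

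Fix a nonprincipal ultrafilter $\omega$. Let $K_\omega\supset K$ be the field of bounded sequences in $K$ modulo those tending to $0$ along $\omega$. The sequence $\beta_k^{-1}g^{-k}$ defines a nonzero operator $B$ over $K_\omega$. By Burnside's theorem $\mathbb G$ spans $\mathrm{End}(W)$. So for nonzero operators $Y,Y'$ over $K_\omega$, the condition $YhY'\neq0$ defines a nonempty Zariski open set of $h\in\mathbb G$. As $\mathbb G$ is irreducible and $H^\circ$ is dense in it, we can choose $a\in H^\circ$ such that both operators $\Pi a^{\pm1}B$ are nonzero. They have rank one, and they are the classes of $\gamma_k^{-1}(g^kag^{-k})^{\pm1}$.

Put $y_i=u_i\,g^kag^{-k}\,u_i'$, where $u_1,u_2,u_1',u_2'\in H^\circ$. For each of the four letters $y=y_i^{\pm1}$, the class of $\gamma_k^{-1}y$ is a rank one operator $f_y(\cdot)\,p_y$. If $y'\neq y^{-1}$, the condition $f_y(p_{y'})\neq0$ has the form $YhY'\neq0$, where $h$ is one of
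$$u_i'u_j,\qquad u_i^{-1}u_j'^{-1},\qquad u_i'u_j'^{-1}\ (i\neq j),\qquad u_i^{-1}u_j\ (i\neq j).$$
These are nonempty open conditions on $\mathbb G^4$, so we may assume that they all hold.

Lift $f_y$ and $p_y$ to bounded sequences. There is $c_0>0$ such that, for every $\eta>0$ and $\omega$-almost all $k$,
$$\|p_y\|\geq c_0,\qquad|f_y(p_{y'})|\geq c_0\ \ (y'\neq y^{-1}),\qquad\|\gamma_k^{-1}y-f_y(\cdot)\,p_y\|\leq\eta^2 .$$
Fix a small $\eta$, and then such a $k$ with $|\gamma_k|c_0\geq4$. If $y'\neq y^{-1}$ and $\|e\|\leq\eta$, then $y(p_{y'}+e)=\gamma\,(p_y+e')$ with $|\gamma|\geq2$ and $\|e'\|=O(\eta^2)\leq\eta$. By iteration, a reduced word of length $l$ has norm at least a constant times $2^l$.
\end{proof}

We need coordinates on $\cA$ which lie in $\cZ$ and can be computed with group elements. A \emph{frame} consists of $\delta\in\cZ$, elements $e_1,\dots,e_d\in\cA$, and maps $\lambda_1,\dots,\lambda_d:\cA\to\cZ$ with two properties. Each $\lambda_j$ is a finite sum of maps $x\mapsto\pm axb$ with $a,b\in\Gamma$, and
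\begin{equation}\label{frame}
\delta x=\sum_{j}\lambda_j(x)e_j\quad(x\in\cA),\qquad\lambda_j(e_i)=\delta\cdot\mathbf 1_{i=j}.
\end{equation}
Their existence is a form of Razmyslov's construction of central polynomials; see \cite{Row80}.

\begin{lemma}\label{frames}
Let $\chi:\cO\to F$ be a homomorphism to a field, and suppose $e_1,\dots,e_d\in\cA$ map to a basis of $\Mat_n(F)$. Then they belong to a frame with $\chi(\delta)\neq0$.
\end{lemma}

\begin{proof}
Consider the multilinear function
$$\Phi(x;y)=\tr\sum_{\tau\in\mathfrak S_d}\mathrm{sgn}(\tau)\,x_{\tau(1)}y_1\cdots x_{\tau(d)}y_d,$$
which is alternating in $x$. If $x_k=E_{a_kb_k}$ runs over the matrix units and $y_k=E_{b_ka_{k+1}}$, with indices mod $d$, then only $\tau=1$ contributes and $\Phi=1$. So we can choose $y_k\in\{e_1,\dots,e_d\}$ such that $D=\Phi(e;y)$ satisfies $\chi(D)\neq0$.

By cyclicity of the trace, replacing $e_j$ by $x$ in the first group of variables of $\Phi(e;y)$ gives $\tr(xf_j)$ for some $f_j\in\cA$. Then $\tr(e_if_j)=D\cdot\mathbf 1_{i=j}$. It follows that
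$$\sum_j\tr(xf_j)e_j=Dx,\qquad\sum_ke_kxf_k=D\tr(x).$$
Indeed, for invertible $D$ these are the usual identities for dual bases. Hence they hold for generic matrices over $\Z$, and so over every commutative ring. Now take $\lambda_j(x)=\sum_ke_kxf_jf_k=D\tr(xf_j)$ and $\delta=\lambda_1(e_1)=D^2$.
\end{proof}

\begin{lemma}\label{extend}
Let $\psi:\cZ\to K$ be a homomorphism to an algebraically closed field, with $\psi(\delta)\neq0$ for some frame. Then $\psi$ extends to a homomorphism $\rho:\cA\to\Mat_n(K)$ with $\det\rho(\Gamma)$ finite. For every frame with $\psi(\delta)\neq 0$, the matrices $\rho(e_j)$ form a basis.
\end{lemma}

\begin{proof}
Let $\mathcal B=\cA\otimes_\cZ K$. For a frame with $\psi(\delta)\neq0$, the maps $\lambda_j$ extend to linear forms on $\mathcal B$, and \eqref{frame} shows that the $e_j$ form a basis. A nonzero ideal of $\mathcal B$ contains an $x$ with some $\lambda_j(x)\neq0$. It then contains the scalar $\lambda_j(x)=\sum\pm axb$. So $\mathcal B$ is simple, and $\mathcal B\cong\Mat_n(K)$. This gives $\rho$.

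By the second identity in \eqref{frame}, the $e_j$ are also a basis of $\Mat_n(\cO[1/\delta])$. In this basis left multiplication by $g\in\Gamma$ has the matrix $(\lambda_j(ge_i)/\delta)$, with entries in $\cZ[1/\delta]$ and determinant $(\det g)^n=1$. Applying $\psi$ gives $(\det\rho(g))^n=1$.
\end{proof}

\section{Preliminaries on random walks}\label{rw}

In this section $\mu$ is a symmetric probability measure on $\Gamma$ with finite support, and $w_1,w_2,\dots$ are independent with law $\mu^{(l)}$. The first lemma uses the forward and backward martingales of Lyons and Zheng \cite{LZ88}.

\begin{lemma}\label{gauss}
Let $k\geq1$, and suppose $h_0,\dots,h_k\in\Gamma$ and the elements of the support of $\mu$ have length at most $L$. Then for $m\in\cM$ and $\theta>0$,
$$\E\,m\big(\kappa(h_0w_1h_1\cdots w_kh_k)^\theta\big)\leq\exp\big(3\theta Lk+\theta^2L^2kl/2\big).$$
\end{lemma}

\begin{proof}
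For $\phi\neq0$ put $c(g,\phi)=\log\kappa(g,\phi)$ and $\bar c(\phi)=\sum_s\mu(s)c(s,\phi)$. Then $|c(g,\phi)|\leq|g|$. Write $w=h_0w_1\cdots w_kh_k$ as a product $s_1s_2\cdots$ of $kl$ random steps and the $k+1$ fixed steps $h_j$, and put $\phi_i=\phi s_1\cdots s_i$. Summing over the random steps only, define
$$F=\sum_i\big(c(s_i,\phi_{i-1})-\bar c(\phi_{i-1})\big),\qquad B=\sum_i\big(c(s_i^{-1},\phi_i)-\bar c(\phi_i)\big).$$
We have $c(s_i^{-1},\phi_i)=-c(s_i,\phi_{i-1})$, and in $F-B$ the terms $\bar c$ telescope within each block $w_j$. Therefore
$$c(w,\phi)\leq\tfrac12(F-B)+3Lk .$$
For fixed $\phi$, the sum $F$ is a martingale whose increments lie, conditionally, in intervals of length $2L$. Hoeffding's lemma gives $\E\,e^{\pm\theta F}\leq e^{\theta^2L^2kl/2}$.

The sum $B$ is the sum $F$ formed with the word $w^{-1}$ and the starting point $\phi w$. Since $m$ is invariant and $\mu$ is symmetric, $\E\,m(e^{-\theta B})\leq e^{\theta^2L^2kl/2}$ as well. The Cauchy--Schwarz inequality finishes the proof.
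\end{proof}

Call $p:\cA\to[0,\infty)$ \emph{subadditive} if $p(0)=0$ and $p(a\pm b)\leq p(a)+p(b)$. In the next lemma it is important that $T_l$ does not depend on $p$.

\begin{lemma}\label{typical}
There is $C>0$, and for each $l\geq2$ a set $T_l\subset\Gamma$ with $\mu^{(l)}(T_l)\geq1/2$, such that
$$p(g)\leq l^C\,\E\,p(w_1)$$
for all $g\in T_l$ and all subadditive $p$.
\end{lemma}

\begin{proof}
Write $\cO$ as a quotient of $\Z[x_1,\dots,x_u]$. A matrix in the support of $\mu^{(l)}$ has entries given by polynomials of degree $O(l)$ with coefficients of size $e^{O(l)}$. The subset sums of $k$ such matrices therefore take at most $(ke^{O(l)})^{O(l^u)}$ values. If they are all distinct, then $k\leq D$, for an integer $D=O(l^{u+1})$.

In any list of $4D$ such matrices, take a maximal sublist with distinct subset sums. It has at most $D$ members, and each remaining matrix is a combination of them with coefficients $0,\pm1$. By symmetry, $w_1$ is such a combination of $w_2,\dots,w_{4D}$ with probability at least $3/4$.

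Let $T_l$ be the set of $g$ which are such a combination of $w_2,\dots,w_{4D}$ with probability at least $1/2$. Then $\mu^{(l)}(T_l)\geq1/2$. For $g\in T_l$ we get $p(g)/2\leq\E\sum_{i\geq2}p(w_i)\leq4D\,\E\,p(w_1)$.
\end{proof}

\section{A seminorm on the scalars}\label{seminorm}

In this section and the next we assume $\cM\neq\emptyset$. For $t\in\cZ$, let $\sigma(t)$ be the infimum of those $\tau>0$ for which there are $\theta\in(0,1]$ and $C$ with
$$m\big(\kappa(t^k)^\theta\big)\leq C\tau^{\theta k}\qquad\text{for all }k\geq0\text{ and all }m\in\cM.$$
By Jensen's inequality, such a bound persists when $\theta$ is decreased.

\subsection{Absolute values}

\begin{lemma}\label{holder}
If $\tau_i>\sigma(t_i)$ for $1\leq i\leq u$, there are $\theta\in(0,1]$ and $C$ such that
\begin{equation}\label{monomial}
m\big(\kappa(t_1^{k_1}\cdots t_u^{k_u})^\theta\big)\leq C\,(\tau_1^{k_1}\cdots\tau_u^{k_u})^\theta
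\end{equation}
for all $k_i\geq0$ and $m\in\cM$. Moreover $\sigma(0)=0$, $\sigma(1)=1$, and
$$\sigma(t\pm t')\leq\sigma(t)+\sigma(t'),\qquad\sigma(tt')\leq\sigma(t)\sigma(t'),\qquad\sigma(t^k)=\sigma(t)^k .$$
\end{lemma}

\begin{proof}
For $z\in\cZ$ the map $\phi\mapsto\phi z$ commutes with $\Gamma$, and $\kappa(z)$ is bounded. So the image of $m\in\cM$ under this map, restricted to $X\setminus\{0\}$, is an element of $\cM$ times a number in $[0,1]$. By \eqref{kappa},
$$\kappa(t_1^{k_1}\cdots t_u^{k_u},\phi)=\prod_i\kappa(t_i^{k_i},\phi z_i),\qquad z_i=t_1^{k_1}\cdots t_{i-1}^{k_{i-1}}.$$
H\"older's inequality now gives \eqref{monomial}, and hence submultiplicativity.

For $\tau>\sigma(t)$ and $\tau'>\sigma(t')$, the binomial theorem and \eqref{monomial} give
$$m\big(\kappa((t\pm t')^k)^\theta\big)\leq C\sum_{j=0}^k\Big(\tbinom kj\tau^j\tau'^{\,k-j}\Big)^\theta\leq C(k+1)(\tau+\tau')^{\theta k}.$$
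This is the triangle inequality. Finally $\kappa(t^{jk+b})=O(\kappa(t^{jk}))$ for $0\leq b<k$, so $\sigma(t)^k\leq\sigma(t^k)$.
\end{proof}

We use the following form of the spectral radius formula.

\begin{thmx}[Berkovich {\cite[Theorem 1.3.1]{Ber90}}]\label{berk}
In a nonzero commutative Banach ring, $\lim_k\|t^k\|^{1/k}$ is the maximum of $|t|$ over all multiplicative seminorms $|\cdot|\leq\|\cdot\|$.
\end{thmx}

A \emph{$\sigma$-point} is a homomorphism $\psi:\cZ\to K$ with $|\psi(t)|\leq\sigma(t)$ for all $t$. Here $K$ is either an algebraically closed field with a non-Archimedean absolute value, or $\C$ with a power of its usual absolute value. By Ostrowski's theorem, every multiplicative seminorm bounded by $\sigma$ comes from a $\sigma$-point. So Theorem \ref{berk}, applied to the separated completion of $(\cZ,\sigma)$, gives
\begin{equation}\label{max}
\sigma(t)=\max\{|\psi(t)|:\psi\text{ a $\sigma$-point}\}.
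\end{equation}

\subsection{Boundedness at $\sigma$-points}

\begin{lemma}\label{slow}
Fix $\mu$ as in Section \ref{rw}, and a frame. Then $\sigma(\lambda_j(g))\leq\exp(O(\sqrt{l\log l}))$ for all $j$ and all $g\in T_l$.
\end{lemma}

\begin{proof}
Suppose $\lambda_j$ is a sum of $Q$ maps $x\mapsto\pm axb$. Then $\lambda_j(g)^k$ is a signed sum of $Q^k$ elements $h_0gh_1\cdots gh_k$. The lengths of the $h_i$, and of the elements in the support of $\mu$, are bounded by a constant $L$.

Let $m\in\cM$ and $0<\theta\leq1$. For all $a,b\in\cA$ the function $x\mapsto m(\kappa(axb)^\theta)$ is subadditive. So Lemma \ref{typical} lets us replace the $k$ copies of $g$, one at a time, by $w_1,\dots,w_k$, at the cost of a factor $l^C$ each. By Lemma \ref{gauss},
$$m\big(\kappa(\lambda_j(g)^k)^\theta\big)\leq\big(Q\,l^Ce^{3\theta L+\theta^2L^2l/2}\big)^k .$$
Hence $\log\sigma(\lambda_j(g))\leq\theta^{-1}\log(Ql^C)+3L+\theta L^2l/2$. Take $\theta=\sqrt{(\log l)/l}$.
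\end{proof}

\begin{proposition}\label{bounded}
Let $\psi:\cZ\to K$ be a $\sigma$-point with $\psi(\delta)\neq0$ for some frame. Let $\rho:\cA\to\Mat_n(K)$ extend $\psi$, and suppose $\rho(\Gamma)$ is $n$-irreducible with $\det\rho(\Gamma)$ finite. If $K$ is non-Archimedean, then $|\psi|\leq1$ on $\cZ$. If $K$ is Archimedean, then $\rho$ is conjugate to a unitary homomorphism.
\end{proposition}

\begin{proof}
Suppose some element of $\rho(\Gamma)$ has an eigenvalue of absolute value greater than $1$. Lift the elements $y_1,y_2$ of Lemma \ref{pingpong} to $\Gamma$, and let $\mu$ be uniform on these lifts and their inverses. A random word of length $l$ in these four letters has reduced length at least $l/4$ with probability tending to $1$. So for large $l$ some $g\in T_l$ has $\|\rho(g)\|\geq ce^{cl/4}$. On the other hand
$$\psi(\delta)\rho(g)=\sum_j\psi(\lambda_j(g))\rho(e_j)$$
has norm $e^{o(l)}$ by Lemma \ref{slow}. This is a contradiction.

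Hence the traces of $\rho(\Gamma)$ are bounded. As $\rho(\Gamma)$ contains a basis of $\Mat_n(K)$ and the trace form is nondegenerate, $\rho(\Gamma)$ is bounded. In the Archimedean case it is then conjugate into $\mathrm U(n)$. In the non-Archimedean case its additive span $\rho(\cA)$ is bounded too. So the powers of each $\psi(t)$ are bounded, and $|\psi(t)|\leq1$.
\end{proof}

\subsection{Gaining a factor}
So far we have not used that the means in $\cM$ are concentrated near $0$. We use it now. Fix an integer $\ell$ with $2^\ell>2d$.

\begin{proposition}\label{gain}
Fix a frame and $P'\in\cZ$, and put $P=\delta P'$. Suppose $\sigma\leq1$ on the finite set
\begin{equation}\label{T}
T=\{2^\ell P\}\cup\big\{P'\lambda_j(ge):\ 1\leq j\leq d,\ |g|\leq\ell,\ e\in\{1,e_1,\dots,e_d\}\big\}.
\end{equation}
Then $\sigma(P)<1/2$.
\end{proposition}

\begin{proof}
We first claim that if $h\geq 1$ is an integer and $N(\phi)\leq2^{-2h-1}$, then
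\begin{equation}\label{grow}
N(\phi b)\geq2^hN(\phi)\qquad\text{for some }b\in\{2^h\}\cup\{g\in\Gamma:|g|\leq h\}.
\end{equation}
Let the maximum defining $N(\phi)$ be attained at $g$. If $|g|\geq h$, take for $b$ the first $h$ letters of a shortest word for $g$. If $|g|<h$, then $\|\phi(g)\|\leq2^{-h-1}$, so $\|2^h\phi(g)\|=2^h\|\phi(g)\|$ and $b=2^h$ works.

Now let $k\geq1$ and $h=\ell k$. The element $2^hP^k$ is a monomial of degree $k$ in $T$. If $|g|\leq h$, write $P^kg=(Pg_1)\cdots(Pg_k)$ with $|g_i|\leq\ell$. Expanding from the right by $Pg_ie=\sum_jP'\lambda_j(g_ie)e_j$, we express $P^kg$ as a sum of $d^k$ terms $ze_j$, where $z$ is a monomial of degree $k$ in $T$. Applying \eqref{grow} to $\phi P^k$, we find that for all $\phi$ in a neighborhood of $0$,
$$2^{\ell k}\kappa(P^k,\phi)\leq Cd^k\max_z\kappa(z,\phi).$$
Here $C$ is independent of $k$, and there are at most $(k+1)^{|T|}$ monomials $z$. The neighborhood has full mass for every $m\in\cM$. So for any $\tau>1$, \eqref{monomial} gives $\theta$ and $C'$ with
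$$m\big(\kappa(P^k)^\theta\big)\leq C'(k+1)^{|T|}(2^{-\ell}d\tau)^{\theta k}.$$
Hence $\sigma(P)\leq2^{-\ell}d<1/2$.
\end{proof}

\section{A descent technique}\label{descent}

\begin{proposition}\label{desc}
If $P\in\cZ$ and $\sigma(P)<1/2$, then $P$ is contracting.
\end{proposition}

\begin{proof}
Let $(\nu_i)$ and $J_i$ be as in \eqref{contract}, and let $\eta>0$ be small. By Markov's inequality there is $M\geq1$ such that
$$Y=\{\phi:\kappa(P^M,\phi)>2^{-M}\}$$
has $m(Y)\leq\eta$ for all $m\in\cM$. Put $k_i=\lfloor J_i/M\rfloor$. Replacing $J_i$ by $Mk_i$ decreases the quantity in \eqref{contract} by at most a factor depending on $M$. On the invariant set where $\phi P^{Mk_i}=0$ there is nothing to prove, and there we redefine $k_i=0$.

Choose $L_i\to\infty$ with $\nu_i(N>e^{-L_i})\to0$, and put $\theta_i=L_i^{-1/2}$. We drop the index $i$ from $k,L,\theta$. For $\phi\neq0$ and $0\leq j\leq k$ define
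$$f_j(\phi)=-\log N(\phi P^{Mj})-\frac{Mj}4,\qquad p_j(\phi)=\frac{e^{\theta f_j(\phi)}}{\sum_{j'=0}^ke^{\theta f_{j'}(\phi)}}.$$
We must show that $f_k$ is large. Let $\nu_i'$ be the law of $\phi P^{Mj}$, where $\phi$ has law $\nu_i$ and $j$ is then chosen with probability $p_j(\phi)$.

\medskip
\noindent\textbf{Claim.} The sequence $(\nu_i')$ is admissible.

For $s\in\Sigma$ we have $k(\phi s)=k(\phi)$ and $|f_j(\phi s)-f_j(\phi)|\leq1$, since $P$ is central. So $p_j(\phi s)/p_j(\phi)$ lies between $e^{-2\theta}$ and $e^{2\theta}$, and
$$\|\nu_i's-\nu_i'\|\leq\|\nu_is-\nu_i\|+O(\theta)\to0 .$$
Next suppose $f_0(\phi)\geq L$. If $N(\phi P^{Mj})\geq e^{-L/2}$, then $p_j\leq e^{\theta(f_j-f_0)}\leq e^{-\theta L/2-\theta j/4}$. The total weight of these $j$ is $O(\sqrt Le^{-\sqrt L/2})$, which tends to $0$. This proves the claim.

\medskip
It follows that $\limsup\nu_i'(Y)\leq\eta$. Let $b(\phi)$ be the sum of $p_j(\phi)$ over those $j$ with $\phi P^{Mj}\in Y$. Outside a set of $\nu_i$-measure at most $\sqrt\eta+o(1)$, we have $b(\phi)\leq\sqrt\eta$ and $f_0(\phi)\geq L$. Fix such a $\phi$.

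If $\phi P^{Mj}\notin Y$, then $f_{j+1}-f_j\geq M(\log2-\frac14)\geq M/4$. In all cases $f_{j+1}-f_j\geq-CM$, where $C$ depends on the bound for $\kappa(P)$ but not on $M$ or $\eta$. Using $e^x-1\geq x$, we get
$$p_k\geq p_k-p_0=\sum_{j<k}p_j\big(e^{\theta(f_{j+1}-f_j)}-1\big)\geq\theta M\Big(\frac{1-p_k-b}4-Cb\Big).$$
If $\eta$ is small and $p_k\leq1/2$, the right side is at least $\theta/16$. So $p_k\geq\theta/16$ in any case, for large $i$. Since $p_k\leq e^{\theta(f_k-f_0)}$,
$$f_k\geq L-\sqrt L\,\log(16\sqrt L)\longrightarrow\infty .$$
As $\eta$ was arbitrary, \eqref{contract} follows.
\end{proof}

\section{Proof of Proposition \ref{key}}\label{proofkey}

We need one more published result.

\begin{thmx}[Thom \cite{Tho13}]\label{thom}
For every $n$ and $\eta>0$ there is a nontrivial element $w$ of the free group of rank two such that $\|w(x,y)-1\|\leq\eta$ for all $x,y\in\mathrm U(n)$.
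\end{thmx}

The group $\Gamma$ has finitely many subgroups $\Gamma'$ of index at most $n$. Each $\chi(\Gamma')$ is absolutely irreducible, so by Lemma \ref{frames} there is a frame with all $e_j\in\Gamma'$ and $\chi(\delta_{\Gamma'})\neq0$. Let $\delta_*$ be the product of all the $\delta_{\Gamma'}$. Let $(\delta,e_j,\lambda_j)$ be the frame for $\Gamma'=\Gamma$.

There is $Q$ such that $\|\rho(\lambda_j(x))\|\leq Q\|\rho(x)\|$ for all $j$, all $x\in\cA$ and all unitary $\rho$. By Lemma \ref{semisimple}, the infinite group $\chi(\Gamma)$ is not virtually solvable. By the Tits alternative \cite{Tit72}, two elements of $\Gamma$ have images generating a free group of rank two. Substituting them in Theorem \ref{thom}, we obtain $w\in\Gamma$ with $\chi(w)\neq1$ and $\|\rho(w)-1\|\leq1/(2Q)$ for all unitary $\rho$. By \eqref{frame}, some $z=\lambda_j(w-1)$ satisfies
$$\chi(z)\neq0,\qquad\|\rho(z)\|\leq\tfrac12\quad\text{for all unitary }\rho .$$
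Put $P'=\delta_*z^u$ and $P=\delta P'$, so that $\chi(P)\neq0$. Each element of the set $T$ in \eqref{T} is $z^u$ times an element of $\cA$ independent of $u$. So for large $u$ we have $\|\rho(t)\|\leq1$ for all $t\in T$ and all unitary $\rho$. In particular $\|\rho(P)\|\leq2^{-\ell}<1$.

If $\cM$ is empty, there are no admissible sequences and $P$ is contracting. Otherwise let $\psi$ be a $\sigma$-point. If $\psi(\delta_*)=0$, then $\psi$ vanishes on $T$. If $\psi(\delta_*)\neq0$, let $\rho$ be given by Lemma \ref{extend}. Every $\rho(\Gamma')$ contains a basis of $\Mat_n(K)$, so $\rho(\Gamma)$ is $n$-irreducible. Both cases of Proposition \ref{bounded} give $|\psi|\leq1$ on $T$.

By \eqref{max}, $\sigma\leq1$ on $T$. Proposition \ref{gain} gives $\sigma(P)<1/2$, and Proposition \ref{desc} shows that $P$ is contracting.\qed

\section{Proofs of the theorems for finite rings}\label{finite}

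Let $\cO$ be the coordinate ring over $\Z$ of $(\SL_n)^r$, and let $\Gamma$ be generated by the $r$ generic matrices. An $r$-tuple in $\SL_n(R)$ is the same as a homomorphism $\chi:\cO\to R$. Let $I\subset\cO$ be the ideal generated by all contracting scalars. Since $\cO$ is Noetherian, finitely many contracting scalars $P_1,\dots,P_u$ generate $I$. These objects depend only on $n$ and $r$.

In both Theorem \ref{main} and Theorem \ref{main1} we have the following data: a finite ring $R$; a homomorphism $\chi:\cO\to R$; a module $V=\cA v\subset R^n$ which is a normal subgroup of a group $E$; and a symmetric set $S\ni v$ of at most $r$ elements of $E$, acting on $V$ through the tuple $\chi$. In Theorem \ref{main}, $\chi$ lists the linear parts of $S$, with repetitions if needed. There $V=R^n$, because $\SL_n(R)$ spans $\Mat_n(R)$ additively and $v$ is primitive.

\begin{lemma}\label{reduce}
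For every $B$ there is $\varepsilon>0$ such that, for all data as above with $|V/\sum_jP_jV|\leq B$, the set $S$ has spectral gap $\varepsilon$ on every unitary representation of $E$ with no nonzero $V$-fixed vector.
\end{lemma}

\begin{proof}
Suppose not. Since $-\langle\Delta f,f\rangle=\frac1{2|S|}\sum_s\|\pi(s)f-f\|^2$, Lemma \ref{spectral} gives an admissible sequence $(\nu_i)$ supported on finite submodules $\widehat V_i\subset X$.

Choose constants $J_i$ so large that $e^{J_i/4}N\geq1$ on $\widehat V_i\setminus\{0\}$. By \eqref{contract}, the invariant set $\{\phi:\phi P_1^{J_i}=0\}$ has $\nu_i$-measure tending to $1$. Conditioning on it keeps the sequence admissible. On this set let $J(\phi)$ be the largest $j$ with $\phi P_1^j\neq0$. This is an invariant function, so $\phi\mapsto\phi P_1^{J(\phi)}$ commutes with $\Gamma$. By \eqref{contract} again, the images of the $\nu_i$ under this map form an admissible sequence. It is supported on characters killed by $P_1$.

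Repeat this with $P_2,\dots,P_u$. We obtain an admissible sequence supported on nonzero characters $\phi$ of $V_i/\sum_jP_jV_i$. This group has order at most $B$, so it is generated by the images of $gv_i$ with $|g|\leq B$. Therefore $N(\phi)\geq2^{-B}/B$, contradicting admissibility.
\end{proof}

\begin{lemma}\label{locus}
There is $C$ such that, whenever a homomorphism $\chi$ from $\cO$ to a field kills $I$, either $\chi(\Gamma)$ is not $n$-irreducible or $|\chi(\Gamma)|\leq C$.
\end{lemma}

\begin{proof}
Otherwise take $\chi_i$ killing $I$, with $\chi_i(\Gamma)$ $n$-irreducible of order at least $i$. Let $\chi$ be their ultraproduct, which also kills $I$. The ball of radius $l$ in $\chi_i(\Gamma)$ has at least $\min\{l,i\}$ elements, so $\chi(\Gamma)$ is infinite. Each subgroup $\Gamma'$ of index at most $n$ is finitely generated, and the words of length at most $d$ in its generators span the matrix algebra under every $\chi_i$. So they do under $\chi$, and $\chi(\Gamma)$ is $n$-irreducible. This contradicts Proposition \ref{key}.
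\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Take $C$ from Lemma \ref{locus}. No maximal ideal of $R$ contains all the $\chi(P_j)$. The finite ring $R$ is integral over $\chi(\cZ)$, so no maximal ideal of $\chi(\cZ)$ contains them all either. Hence $\sum_jP_jV=V$, and Lemma \ref{reduce} applies with $B=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Here $\chi(\Gamma)=\SL_n(R)$, so $\chi$ is onto. Put $R'=R/\chi(I)$. Then $V/\sum_jP_jV=R'^{\,n}$, and by Lemma \ref{reduce} it suffices to bound $|R'|$ in terms of $n$ and $r$.

Let $\Gamma_1$ be the intersection of all subgroups of $\Gamma$ of index at most $\max\{n,C\}$. It has finite index. By Lemma \ref{locus}, its image under a homomorphism from $\cO/I$ to a field never spans the matrix algebra. Hence $\det(\tr(a_ia_j))\in\sqrt I$ for all $a_1,\dots,a_d$ in the additive span of $\Gamma_1$. Fix $e$ with $(\sqrt I)^e\subset I$.

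The image of $\Gamma$ in $\SL_n(R')$ contains all elementary matrices. Let $U$ be the set of $x\in R'$ such that the image of $\Gamma_1$ contains $1+xE_{ab}$ for all $a\neq b$. It is an additive subgroup of index at most $M=[\Gamma:\Gamma_1]^d$. For $x\in U$, the additive span of the image of $\Gamma_1$ contains the $d$ matrices $xE_{ab}$ $(a\neq b)$ and $x^2E_{aa}$. For these the determinant above is $\pm x^{2n(n+1)}$. So $x^{e'}=0$ for all $x\in U$, where $e'=2n(n+1)e$.

For any $y\in R'$, two of $1,y,\dots,y^M$ are congruent modulo $U$. Thus $(y^a-y^b)^{e'}=0$ for some $0\leq b<a\leq M$. Taking $y=2$ bounds the characteristic of $R'$. Also each of the $rd$ generators of the ring $R'$ satisfies a monic integer equation of degree at most $Me'$. So $|R'|$ is bounded.

The last assertion of the theorem follows because a translation invariant function on $R^n$ is constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cayley}]
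Let $U^+$ and $U^-$ be the block upper and lower unipotent subgroups, each isomorphic to $R^n$. Suppose a unit vector $f$ in a unitary representation of $\SL_{n+1}(R)$ is moved by at most $\eta$ by the given generators. Apply Theorem \ref{main} to $\SL_n(R)\ltimes U^\pm$, using the inverse transpose for $U^-$. It shows that the component of $f$ orthogonal to the $U^\pm$-fixed vectors has norm $O(\eta)$. So every element of $U^+\cup U^-$ moves $f$ by $O(\eta)$.

Every elementary matrix lies in $U^+\cup U^-$ or is a commutator of two of its elements. Since $R$ is a product of local rings, Gaussian elimination writes each element of $\SL_{n+1}(R)$ as a product of $O_n(1)$ elementary matrices. So the whole group moves $f$ by $O(\eta)$. For $\eta$ small in terms of $n$ and $r$, the average of the orbit of $f$ is a nonzero invariant vector.
\end{proof}

\section{Proofs of the theorems for infinite groups}\label{infinite}

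\begin{proof}[Proof of Theorem \ref{relT}]
Suppose a homomorphism $\cO\to\C$ maps $\Gamma$ to a bounded group. Then $\Gamma\ltimes\cO^n$ acts on $\C^n$ by affine isometries of a Hermitian metric, and $\cO^n$ has unbounded orbits. Relative property (T) would force these orbits to be bounded \cite{Jol05}, so it fails.

Conversely, suppose there is no such homomorphism but relative property (T) fails. By Lemma \ref{spectral}, $\cM\neq\emptyset$. Here $\cA=\Mat_n(\cO)$ and $\cZ=\cO$. The matrix units form a frame with $\delta=1$ and $\lambda_{ab}(x)=\sum_cE_{ca}xE_{bc}$.

Let $\psi$ be a $\sigma$-point. If $\psi(\cO)$ is finite, then $|\psi|\leq1$. Otherwise $\psi(\Gamma)$ is $n$-irreducible. The Archimedean case of Proposition \ref{bounded} is excluded by hypothesis, so again $|\psi|\leq1$. By \eqref{max}, $\sigma\leq1$ on $\cO$. Proposition \ref{gain} with $P'=1$ gives $\sigma(1)<1/2$, which is absurd.
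\end{proof}

\begin{proof}[Proof of Theorem \ref{euclid}]
Let $\Gamma$ be generated by the rotation parts of $S$, let $\cO\subset\R$ be generated by their entries, and let $v\in S$ be the translation. Subgroups of finite index in $\Gamma$ are dense in $\SO(n)$ and $n\geq3$, so $\Gamma$ is infinite and $n$-irreducible. The inclusion $\cA\subset\Mat_n(\C)$ is unitary. Proposition \ref{key} gives a contracting real number $P$ with $0<|P|<1$.

For $\xi\in\R^n$ define $\phi_\xi\in X$ by $\phi_\xi(a)=\langle\xi,av\rangle\bmod1$. If $\phi_\xi=0$, then $\langle\xi,gv\rangle$ is an integer for all $g\in\SO(n)$. It is then constant in $g$, so $\xi=0$. In particular $\pi_t$ has no nonzero vector fixed by $V=\cA v$.

If the theorem fails, Lemma \ref{spectral} gives numbers $t_i\geq1$ and an admissible sequence with $\nu_i$ supported on $\{\phi_\xi:|\xi|=t_i\}$. Choose integers $J_i\geq0$ with $1\leq|P|^{J_i}t_i\leq1/|P|$. We have $\phi_\xi P^{J_i}=\phi_{P^{J_i}\xi}$. The function $\xi\mapsto N(\phi_\xi)$ is continuous and positive on the compact set $1\leq|\xi|\leq1/|P|$, so it is bounded below there. This contradicts \eqref{contract}.
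\end{proof}

\begin{proof}[Proof of Corollary \ref{selfsim}]
We argue as in \cite{LV16b}. Let $F$ be the Fourier transform of the law in question, and put $F_t(\xi)=F(t\xi)$ for $\xi\in\mathbb S^{n-1}$. Then $F_t=A_tF_{\lambda t}$, where
$$A_t=\frac{\pi_t(1,v)+\pi_t(1,-v)}2\cdot\frac1{|S|}\sum_{s\in S}\pi_t(s,0).$$
Suppose $\|A_tf\|\geq1-\eta$ for a unit vector $f$. Since $1\in S$, the vector $f$ is moved by $O(\sqrt\eta)$ by $S$, and then also by the translation $2v$. Theorem \ref{euclid} therefore gives $\|A_t\|\leq1-c$ for all $t\geq1$, with $c>0$ independent of $\lambda$. Hence
$$\|F_t\|_2\leq(1-c)^{\lfloor\log t/\log(1/\lambda)\rfloor}\qquad(t\geq 1).$$
For $\lambda$ close to $1$ this is $O(t^{-n-j-1})$. Then $|\xi|^jF(\xi)$ is integrable, and the density is $C^j$.
\end{proof}

\end{document}
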